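\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\title{Trianalytic subvarieties, Dynkin diagrams\\
and hyperk\"ahler manifolds without isometries}
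\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $m\geq 1$ and $n\geq 3m$ we construct a hyperk\"ahler manifold
of $K3^{[n]}$ type which has no non-trivial isometries, but contains a
trianalytic, hence totally geodesic, submanifold of $K3^{[m]}$ type.
We attach to a trianalytic subvariety a real number, its index, which
is rational for fixed loci. For all known deformation types, an index
smaller than $4$ has the form $4\cos^2(\pi/h)$, as in Jones' theorem
on subfactors. For $K3^{[n]}$ type this leaves $23$ possible values
strictly between $1$ and $4$. We realize $18$ of them, using
non-invertible functors on derived categories of K3 surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a compact Riemannian manifold $M$ with holonomy $Sp(n)$. It
carries a $2$-sphere of parallel complex structures, and a closed
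subset which is analytic for each of them is said to be
{\bf trianalytic}. Such subsets are totally geodesic, their
normalizations are again compact hyperk\"ahler manifolds, and for a
general point of the $2$-sphere they are the only complex subvarieties
of $M$ (\cite{V1}, \cite{V2}).

A general deformation of the Hilbert scheme of a K3 surface has no
proper trianalytic subvarieties of positive dimension (\cite{V3}).
Kaledin and Verbitsky, following a suggestion of Kuznetsov, found
examples in generalized Kummer varieties as fixed loci of an
involution (\cite{KV}). Later work has gone in two directions. For
generic metrics there are strong restrictions (\cite{KV}, \cite{GK},
\cite{SV}). For metrics with symmetries, the fixed loci have been
studied in detail (\cite{BO}, \cite{KMO}). As far as we know, every
proper positive-dimensional example found so far lies in the fixed
locus of an automorphism.

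Do all trianalytic subvarieties come from symmetries? We show that
they do not.

\begin{theorem}\label{main.golden}
Let $m\geq1$ and $n\geq 3m$. There exists a hyperk\"ahler manifold $M$
of $K3^{[n]}$ type such that
\begin{itemize}
\item the identity is the only isometry of $M$, and
\item $M$ contains a smooth trianalytic subvariety of $K3^{[m]}$ type.
\end{itemize}
\end{theorem}

The smallest case is a totally geodesic K3 surface in a simply
connected Ricci-flat $12$-manifold without isometries.

These subvarieties belong to a family governed by Dynkin diagrams.
Let $\iota:Y\to M$ be the normalization of a trianalytic subvariety
$X$, and assume that $Y$ also has full holonomy $Sp(m)$. We then say
that $X$ is {\bf simple}, and define its {\bf index} by
\[
 c(X)=q_Y(\iota^*\omega)/q_M(\omega).
\]
Here $\omega$ is the K\"ahler class, and $q_Y$, $q_M$ are the integral
Beauville--Bogomolov forms. The index of a component of a fixed locus
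is rational (Proposition~\ref{fixed}). The subvarieties of
Theorem~\ref{main.golden} have index $(3+\sqrt5)/2$.

\begin{theorem}\label{main.index}\leavevmode
\begin{enumerate}
\item Let $X$ be a simple trianalytic subvariety of a manifold of
$K3^{[n]}$ type with an arbitrary hyperk\"ahler metric. If $c(X)<4$,
then $c(X)=4\cos^2(\pi/h)$, the squared norm of the Dynkin diagram
$A_{h-1}$. Moreover, either $3\leq h\leq 16$, or
\[
 h\in\{18,20,21,22,24,26,28,30,36,42\}.
\]
\item All these values occur, except possibly those with
$h=11,21,26,28,36$.
\end{enumerate}
\end{theorem}

The value $h=3$ is given by $X=M$. Sixteen of the other eighteen
realized values are irrational. A version of (i) for all known
deformation types is Theorem~\ref{jones}. We do not know whether the
five remaining values occur. All the subvarieties that we construct
have known deformation type, in agreement with the classification of
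hyperk\"ahler manifolds with $b_2\geq5$ announced in \cite{EM}.

The idea of the construction is to replace a group of automorphisms by
a Temperley--Lieb category of functors. These functors act on the
derived category of a K3 surface. We show that, although not
invertible, they preserve semistability. One of them then maps one
moduli space of stable objects into a larger one. The image is
recognized as trianalytic by a computation in $H^2$.

Several ingredients come from elsewhere. Beckmann and Oberdieck
\cite{BO} describe fixed loci by functors from equivariant categories,
and Proposition~\ref{moduli.map} extends that picture. Our functors
are the permutation defects of Brunner and Roggenkamp \cite{BR}, whose
fusion rules are studied in \cite{DRR} and \cite{GT}. Stability
conditions invariant under a fusion category are studied in
\cite{DHL}. Non-invertible symmetries of K3 sigma models, including
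Fibonacci ones, appear in the physics literature (\cite{AGV},
\cite{AGHV}). K3 surfaces with real multiplication were obtained by
deforming cyclic covers in \cite{GS}. The word ``index'' refers to
\cite{J}. We use two recent preprints, \cite{ALT} and \cite{CC}; the
statements taken from them are Theorems~\ref{alt} and
\ref{transitive}.

\begin{itemize}
\item In Section~\ref{sec.index} we study the index and prove
Theorem~\ref{main.index}~(i).
\item In Section~\ref{sec.functors} we construct the functors and
explain how they produce trianalytic subvarieties.
\item In Section~\ref{sec.values} we choose suitable Mukai vectors and
prove Theorem~\ref{main.index}~(ii).
\item Section~\ref{sec.golden} treats the diagram $A_4$ in detail and
contains the proof of Theorem~\ref{main.golden}.
\item In the Appendix we derive from \cite{ALT} the stability
conditions used in Section~\ref{sec.functors}.
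\end{itemize}

\section{The index of a trianalytic subvariety}\label{sec.index}

\subsection{Hyperk\"ahler preliminaries}

A compact K\"ahler manifold $M$ is {\em simple hyperk\"ahler} if it is
simply connected and $H^{2,0}(M)$ is spanned by a symplectic form
$\Omega$. The group $H^2(M,\Z)$ carries a primitive integral form
$q=q_M$ of signature $(3,b_2-3)$. It satisfies the Fujiki relation
$\int_M\alpha^{2n}=C q(\alpha)^n$, where $2n=\dim_\C M$ and $C>0$.

By Yau's theorem, each K\"ahler class contains a unique hyperk\"ahler
metric. Denote its complex structures by $I,J,K$ and its K\"ahler forms
by $\omega_I,\omega_J,\omega_K$. After rescaling,
$\Omega=\omega_J+\sqrt{-1}\,\omega_K$. The three K\"ahler classes are
orthogonal, have equal squares, and span a positive subspace
$W\subset H^2(M,\R)$. Its complement $W^\perp$ is negative definite. It
consists of the classes which have type $(1,1)$ for each of $I,J,K$.

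Let $X\subset M$ be an irreducible trianalytic subvariety of positive
dimension. By \cite{V2}, its normalization $Y$ is a hyperk\"ahler
manifold, and $\iota:Y\to M$ is an isometric immersion compatible with
$I,J,K$. In particular, $\iota^*$ maps $W$ and $W^\perp$ to the
corresponding subspaces of $H^2(Y,\R)$.

\begin{defn}
The subvariety $X$ is {\em simple} if $Y$ is simple. Its {\em index}
is then the number $c(X)=q_Y(\iota^*\omega_I)/q_M(\omega_I)$.
\end{defn}

The next lemma is Verbitsky's Wirtinger argument (\cite{V1}), expressed
in terms of $q$.

\begin{lemma}\label{wirtinger}
Let $\iota:Y\to M$ be a holomorphic map of simple hyperk\"ahler
manifolds with $\iota^*\Omega\neq0$. Define $c>0$ by
$q_Y(\iota^*\Re\Omega)=c\,q_M(\Re\Omega)$. Then every K\"ahler class
$\omega$ on $M$ satisfies
\[
 q_Y(\iota^*\omega)\geq c\,q_M(\omega).
\]
Equality holds if and only if $\iota(Y)$ is trianalytic for the metric
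in the class $\omega$. In this case $Y$ is the normalization of
$\iota(Y)$, and the index is $c$.
\end{lemma}

\begin{proof}
The form $\iota^*\Omega$ is symplectic, so $\iota$ is an immersion. Let
$\dim_\C Y=2m$. Wirtinger's inequality gives
\[
 \int_Y\iota^*\omega_J^{2m}\leq(2m)!\operatorname{Vol}(Y)
 =\int_Y\iota^*\omega_I^{2m},
\]
with equality exactly when the tangent spaces of $Y$ are
$J$-invariant, that is, quaternionic. Since
$q_Y(\iota^*\omega_J)=c\,q_M(\omega)$, the first two claims follow from
the Fujiki relation on $Y$.

In the case of equality, $Y$ is the universal cover of the
normalization of $\iota(Y)$. A deck transformation preserves the
symplectic form, so its holomorphic Lefschetz number is $m+1$. Hence it
has a fixed point and is trivial.
\end{proof}

\subsection{Restrictions on the index}

\begin{prop}\label{fixed}
If a simple trianalytic subvariety $X$ is a component of the fixed
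locus of a group $G$ of isometries, then $c(X)\in\Q$.
\end{prop}

\begin{proof}
Parallel $2$-forms restrict injectively to $X$, so $G$ fixes
$\omega_I,\omega_J,\omega_K$. Let $\alpha\in W^\perp$ be small and
$G$-invariant. By uniqueness in Yau's theorem, $G$ preserves the
hyperk\"ahler structure defined by $\omega_I+\alpha$. Thus $X$ is
trianalytic for this structure as well. By Lemma~\ref{wirtinger},
$q_Y\circ\iota^*=c(X)\,q_M$ on $H^2(M,\R)^G$. This subspace is defined
over $\Q$, and $q_M$ does not vanish on it.
\end{proof}

\begin{theorem}\label{jones}
Let $M$ be a simple hyperk\"ahler manifold such that the discriminant
group of $H^2(M,\Z)$ is generated by two elements. Let $X\subset M$ be
a simple trianalytic subvariety of index $c$.
\begin{enumerate}
\item The number $c$ is an algebraic integer of degree at most
$b_2(M)/3$, and all its conjugates lie in $(0,c]$.
\item If $c<4$, then $c=4\cos^2(\pi/h)$ for an integer $h\geq3$.
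\end{enumerate}
\end{theorem}

The assumption holds for all known deformation types: the discriminant
group is $(\Z/2)^2$ for O'Grady's sixfold and is cyclic otherwise.

\begin{proof}
Put $H=H^2(M,\Z)$, and define an endomorphism $R$ of $H_\Q$ by
\[
 q_M(R\alpha,\beta)=q_Y(\iota^*\alpha,\iota^*\beta).
\]
It maps $H$ into the dual lattice $H^*$. It acts on $W$ as $c$, and it
is self-adjoint on the definite space $W^\perp$. Apply
Lemma~\ref{wirtinger} to $\omega_I+\alpha$ for small
$\alpha\in W^\perp$. We get
$0\geq q_Y(\iota^*\alpha)\geq c\,q_M(\alpha)$, so all eigenvalues of $R$
lie in $[0,c]$. Each conjugate of $c$ is an eigenvalue of multiplicity
at least $3$. This proves (i), apart from integrality.

Suppose that $c$ has a pole at a prime of $\Q(c)$, with valuation ring
$\mathcal O$. The $c$-eigenvectors of $R$ in $H\otimes\mathcal O$ form
a direct summand $E$ of rank at least $3$, and
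$cE\subset H^*\otimes\mathcal O$. Therefore $(H^*/H)\otimes\mathcal O$
contains the module $cE/E$, which needs at least three generators.
Over a discrete valuation ring, this cannot happen in a module with
two generators.

If $c<4$, Kronecker's theorem gives $c=2+\xi+\xi^{-1}$ for a root of
unity $\xi$ of some order $h\geq3$. Since $c$ is the largest of its
conjugates, $c=2+2\cos(2\pi/h)$.
\end{proof}

For $K3^{[n]}$ type we have $b_2\leq23$, so $\cos(2\pi/h)$ has degree at
most $7$. This gives the list in Theorem~\ref{main.index}~(i).

\begin{remark}
The operator $R$ equips the transcendental Hodge structure of $M$ with
real multiplication by $\Q(c)$. This is why subvarieties of irrational
index are invisible for generic metrics.
\end{remark}

\section{Functors attached to Dynkin diagrams}\label{sec.functors}

\subsection{Maps between moduli spaces}

Let $S$ be a projective K3 surface. Denote its Mukai lattice by
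$\Lambda$; it is even and unimodular of signature $(4,20)$. The
algebraic part $N\subset\Lambda$ has signature $(2,\rho(S))$, and Mukai
vectors satisfy $(v(E),v(F))=-\chi(E,F)$. A Fourier--Mukai functor $B$
acts on $\Lambda$. We denote this action by the same letter, and its
adjoint by $B^\dagger$.

A stability condition $\sigma=(Z,\PP)$ on $D^b(S)$ will always be
numerical, with the support property with respect to $N$
(\cite{Br1}, \cite{Br2}). Here $\PP(\psi)$ is the abelian category of
semistable objects of phase $\psi$. For an interval $I$, the category
$\PP(I)$ is the extension closure of the $\PP(\psi)$ with $\psi\in I$.
We write $Z=(\Xi,\cdot)$ with $\Xi\in N_\C$, and let $P\subset N_\R$ be
the plane spanned by $\Re\Xi$ and $\Im\Xi$.

\begin{theorem}[\cite{CC}]\label{transitive}
Autoequivalences of $D^b(S)$ act transitively on the connected
components of the space of stability conditions.
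\end{theorem}

Consequently the following result, which was proved for Bridgeland's
distinguished component, holds for every $\sigma$.

\begin{theorem}[Bayer--Macr\`\i, Yoshioka; see \cite{BM1}, \cite{BM2}]
\label{bm}
Let $v\in N$ be primitive, with $v^2=2n-2\geq0$ and $Z(v)\neq0$. Assume
that all semistable objects of class $v$ are stable. Then their moduli
space $M(v)$ is a projective hyperk\"ahler manifold of $K3^{[n]}$ type.
The Mukai homomorphism $\theta_v:v^\perp\to H^2(M(v),\Z)$ is a Hodge
isometry (from $v^\perp/\Z v$, if $n=1$). The line
$\theta_v(P\cap v^\perp)$ contains a K\"ahler class.
\end{theorem}

\begin{defn}\label{similitude}
A Fourier--Mukai functor $B:D^b(S)\to D^b(S)$ is a {\em similitude of
ratio $\delta>0$} for $\sigma$ if
\begin{enumerate}
\item for some $\epsilon\in\R$ we have
$Z\circ B=\delta e^{-\pi i\epsilon}Z$, and
$B\PP(\psi)\subset\PP(\psi-\epsilon)$ for all $\psi$;
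\item $B^\dagger$ multiplies the Mukai form by $\delta^2$ on $P$ and on
$H^{2,0}\oplus H^{0,2}$.
\end{enumerate}
\end{defn}

\begin{prop}\label{moduli.map}
Let $B$ be a similitude of ratio $\delta$. Let $v_0\in N$ and $v=Bv_0$
have non-negative squares, and let $Z(v_0)\neq0$. Assume that
\begin{equation}\label{nowall}
 w\in N,\quad Z(w)=\lambda Z(v),\quad 0<\lambda\leq\tfrac12
 \qquad\Longrightarrow\qquad w^2<-2.
\end{equation}
Then Theorem~\ref{bm} applies to $v_0$ and $v$, and $E\mapsto BE$
defines a morphism $\iota:M(v_0)\to M(v)$. For a K\"ahler class in
$\theta_v(P\cap v^\perp)$, this morphism is the normalization of a
trianalytic subvariety of index $\delta^2$.
\end{prop}

\begin{proof}
A strictly semistable object of class $v$ has a stable factor whose
central charge is $\lambda Z(v)$ with $0<\lambda\leq\frac12$. The class
of a stable object has square at least $-2$, so \eqref{nowall} excludes
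this. It also shows that $v$, and hence $v_0$, is primitive. The
functor $B:\PP(\psi)\to\PP(\psi-\epsilon)$ is exact and kills no
non-zero object. Therefore semistable objects of class $v_0$ are stable
too.

Applying $B$ to local universal families gives the morphism $\iota$.
Up to a fixed sign, $\theta_v(w)$ is obtained by pairing $w$ with the
component in $H^2(M(v))\otimes\Lambda$ of the normalized Mukai vector of
a quasi-universal family. Hence
\begin{equation}\label{pullback}
 \iota^*\theta_v(w)=\theta_{v_0}(B^\dagger w),\qquad w\in v^\perp .
\end{equation}
By Definition~\ref{similitude}~(ii), $\iota^*$ multiplies by $\delta^2$
the squares of both $\Re\Omega$ and the given K\"ahler class. Now apply
Lemma~\ref{wirtinger}.
\end{proof}

\subsection{A Perron--Frobenius lemma}

The next lemma is the main step. It says that a functor which obeys the
fusion rules of $A_{h-1}$, and which preserves semistability
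approximately, preserves it exactly.

\begin{lemma}\label{pf}
Let $(Z,\PP)$ be a stability condition, $h\geq4$,
$\delta=2\cos(\pi/h)$ and $\epsilon\in\R$. Let $g$ be an
autoequivalence, and let $B_{-1},\dots,B_{h-1}$ be exact functors with
$B_{-1}=B_{h-1}=0$ and $B_0=\id$. Put $B=B_1$. Assume that
\begin{enumerate}
\item $BB_j\cong B_{j+1}\oplus gB_{j-1}$ for $0\leq j\leq h-2$;
\item $Z\circ g=e^{-2\pi i\epsilon}Z$ and
$g\PP(\psi)=\PP(\psi-2\epsilon)$;
\item $Z\circ B=\delta e^{-\pi i\epsilon}Z$ and
$B\PP(\psi)\subset\PP(\psi-\epsilon-\frac12,\psi-\epsilon+\frac12)$.
\end{enumerate}
Then $B\PP(\psi)\subset\PP(\psi-\epsilon)$ for all $\psi$.
\end{lemma}

\begin{proof}
Denote by $\psi^+(T)$ the largest Harder--Narasimhan phase of an object
$T$, with $\psi^+(0)=-\infty$. Let $E\neq0$ be semistable, and put
\[
 \mu=\max_j\,\bigl(\psi^+(B_jE)+j\epsilon\bigr).
\]
Let $F_j\to B_jE$ be the Harder--Narasimhan factor of phase
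$\mu-j\epsilon$, which may be zero. Put $m_j=|Z(F_j)|$. These numbers
are not all zero, and $m_{-1}=m_{h-1}=0$. We claim that $BF_j$ is
semistable of phase $\nu=\mu-(j+1)\epsilon$, and that
\begin{equation}\label{subharmonic}
 \delta m_j\leq m_{j-1}+m_{j+1},\qquad 0\leq j\leq h-2.
\end{equation}

We may assume $F_j\neq0$. Let $Q$ be the cone of $F_j\to B_jE$. By
(iii), all phases of $BQ[-1]$ are smaller than $\nu$. Hence the map
\begin{equation}\label{injective}
 \Hom(T,BF_j)\longrightarrow\Hom(T,BB_jE)
\end{equation}
is injective for every semistable $T$ of phase at least $\nu$. By (i)
and (ii), $\psi^+(BB_jE)\leq\nu$. Therefore $\psi^+(BF_j)\leq\nu$, and
the phases of $BF_j$ lie in $(\nu-\frac12,\nu]$. Since $Z(BF_j)$ has
argument exactly $\pi\nu$, we get $BF_j\in\PP(\nu)$.

The map $BF_j\to BB_jE$ factors through the Harder--Narasimhan factor
of phase $\nu$, which is $F_{j+1}\oplus gF_{j-1}$. By
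\eqref{injective}, the resulting map has zero kernel in $\PP(\nu)$.
Comparing central charges gives \eqref{subharmonic}.

The numbers $d_j=\sin((j+1)\pi/h)$, $0\leq j\leq h-2$, form a positive
eigenvector of the diagram $A_{h-1}$ with eigenvalue $\delta$. Thus
\[
 \sum_j d_j\,(m_{j-1}+m_{j+1}-\delta m_j)=0,
\]
and all the inequalities \eqref{subharmonic} are equalities. If $m_0$
were zero, all $m_j$ would vanish by induction. So $F_0\neq0$, which
means $F_0=E$. The claim for $j=0$ now proves the lemma.
\end{proof}

\subsection{Cyclic covers}\label{covers}

Let $f(y_1,y_2,y_3)$ be a weighted homogeneous polynomial of degree $h$
with an isolated singularity, whose weights satisfy
$a_1+a_2+a_3=h-1$. Such a polynomial exists for each of the eighteen
values of $h$ that we need:
\[
\begin{array}{r|c|l||r|c|l}
h&a_1,a_2,a_3&f&h&a_1,a_2,a_3&f\\ \hline
4&1,1,1&y_1^4+y_2^4+y_3^4&14&2,4,7&y_1^7+y_1y_2^3+y_3^2\\
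5&1,1,2&y_1^5+y_2^5+y_1y_3^2&15&3,5,6&y_1^5+y_2^3+y_1y_3^2\\
6&1,1,3&y_1^6+y_2^6+y_3^2&16&3,4,8&y_1^4y_2+y_2^4+y_3^2\\
7&1,2,3&y_1^7+y_1y_3^2+y_2^2y_3&18&2,6,9&y_1^9+y_2^3+y_3^2\\
8&1,2,4&y_1^8+y_2^4+y_3^2&20&4,5,10&y_1^5+y_2^4+y_3^2\\
9&1,3,4&y_1^9+y_2^3+y_1y_3^2&22&4,6,11&y_1^4y_2+y_1y_2^3+y_3^2\\
10&2,2,5&y_1^5+y_2^5+y_3^2&24&3,8,12&y_1^8+y_2^3+y_3^2\\
12&1,4,6&y_1^{12}+y_2^3+y_3^2&30&4,10,15&y_1^5y_2+y_2^3+y_3^2\\
13&3,4,5&y_1^3y_2+y_2^2y_3+y_3^2y_1&42&6,14,21&y_1^7+y_2^3+y_3^2
\end{array}
\]
Add a variable $x$ of weight $a_0=1$, and put
\[
 A=\C[x,y_1,y_2,y_3]/(x^h+f),\qquad
 \zeta=e^{2\pi i/h},\qquad\delta=2\cos(\pi/h).
\]
The weights add up to $h$. Therefore the stack
$\mathcal S=[(\operatorname{Spec}A\setminus0)/\C^*]$ is a K3 orbifold.
Let $S$ be the minimal resolution of its coarse space. Denote by
$\D(A)$ the bounded derived category of finitely generated graded
$A$-modules, modulo perfect complexes. Orlov's theorem \cite{Or} and
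the McKay correspondence (\cite{BKR}, \cite{CT}) give equivalences
\begin{equation}\label{orlov}
 D^b(S)\cong D^b(\mathcal S)\cong\D(A).
\end{equation}
The second one sends $E$ to $\bigoplus_{j\geq0}R\Gamma(E(j))$.

Let $t$ be the grading shift $E\mapsto E(1)$ on $\D(A)$. It satisfies
$t^h\cong[2]$. For a subset $J\subset\Z/h$, consider the $A$-bimodule
\[
 B_J=A[x']\Big/\prod_{j\in J}(x'-\zeta^jx),
\]
where $x$ acts on the right as $x'$, and each $y_i$ acts in the same way
on both sides. It is free on each side, so it defines an exact functor
on $\D(A)$. Put
\[
 a=B_{\{1\}},\qquad g=at^{-1},\qquad B_j=B_{\{0,\dots,j\}},
 \qquad B=B_1 .
\]
Under \eqref{orlov}, the autoequivalence $a$ comes from the
automorphism $x\mapsto\zeta^{\pm1}x$ of $S$. Both $a$ and $t$ commute
with all the $B_J$.

The bimodule $B_{h-1}$ is $A\otimes_{\C[y]}A$. Since $\C[y]$ is
regular, the functor $B_{h-1}$ is zero on $\D(A)$. Further,
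\begin{equation}\label{fusion}
 BB_j\cong B_{j+1}\oplus gB_{j-1},\qquad 1\leq j\leq h-2.
\end{equation}
For the analogous graded bimodules over $\C[x]$, this decomposition is
proved in \cite[Theorem~1.1 and Section~3]{GT}. Ours are obtained from
those by the base change $\C[x^h]\to\C[y]$, $x^h\mapsto-f$.

Functors given by bimodules lift to the dg enhancement of $\D(A)$. By
\cite{LO} and \cite{Toen}, they are Fourier--Mukai functors on $D^b(S)$,
and exact sequences of bimodules give exact triangles of kernels. The
two orderings of the factors $x'-x$ and $x'-\zeta x$ give two triangles
\begin{equation}\label{triangles}
 g\to B\to\id,\qquad t^{-1}\to B\to a .
\end{equation}
Therefore the actions on $\Lambda$ satisfy
\begin{equation}\label{relations}
 B=1+g,\qquad(1-a)(1-t^{-1})=0.
\end{equation}
The symplectic form of $S$ is the residue of
$dx\,dy_1dy_2dy_3/(x^h+f)$, so $a$ multiplies it by $\zeta^{\pm1}$. By
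\eqref{relations}, $t$ fixes it. Thus $g$ acts on $H^{2,0}$ by
$\zeta^{\pm1}$.

Write the Hilbert series of a graded $A$-module $E$ as
$K_E(u)/\prod_{i=0}^3(1-u^{a_i})$, and put
\begin{equation}\label{charge}
 Z(E)=K_E(\zeta^{-1})\in\Z[\zeta].
\end{equation}
This vanishes on free modules, and $Z\circ t=\zeta Z$, $Z\circ a=Z$.
Let $k$ be the residue field of $A$. Counting generators in a minimal
matrix factorization, we find
$Z(E)=\sum_{j\in\Z/h}\zeta^j\chi(E,k(j))$. So $Z=(\Xi,\cdot)$, where
$\Xi=-\sum_j\zeta^jv(k(j))$. The vector $\Xi$ is isotropic, since
$t\,\Xi=\zeta^{-1}\Xi$. Moreover,
\begin{equation}\label{positive}
 (\Xi,\overline\Xi)=-hZ(k)=-h\prod_{i=0}^3(1-\zeta^{-a_i})
 =16h\prod_{i=0}^3\sin\frac{\pi a_i}h>0 .
\end{equation}
Hence the plane $P$ is positive definite.

\begin{prop}\label{gepner}
There is a stability condition $\sigma=(Z,\PP)$ on $D^b(S)$ with
central charge \eqref{charge}, such that $t\PP(\psi)=\PP(\psi+2/h)$ and
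$a\PP(\psi)=\PP(\psi)$.
\end{prop}

This is a Gepner type stability condition in the sense of Toda
\cite{Toda}. The proof is given in the Appendix.

\begin{corollary}\label{B.similitude}
The functor $B$ is a similitude of ratio $\delta$ for $\sigma$.
\end{corollary}

\begin{proof}
By \eqref{triangles}, $Z\circ B=(1+\zeta^{-1})Z=\delta e^{-\pi i/h}Z$
and $B\PP(\psi)\subset\PP[\psi-2/h,\psi]$. In view of \eqref{fusion},
Lemma~\ref{pf} applies with $\epsilon=1/h$. This gives
Definition~\ref{similitude}~(i). The isometry $g$ has eigenvalues
$\zeta^{\pm1}$ on $P$ and on $H^{2,0}\oplus H^{0,2}$. So
$BB^\dagger=2+g+g^{-1}$ acts on both as $\delta^2$.
\end{proof}

\section{Trianalytic subvarieties of index less than four}
\label{sec.values}

We keep the notation of Subsection~\ref{covers}. It remains to find
Mukai vectors satisfying \eqref{nowall}. This is possible because
$\delta<2$.

\begin{theorem}\label{values}
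For each $h$ in the table, there are manifolds of $K3^{[n]}$ type, with
$n$ arbitrarily large, which contain a trianalytic subvariety of index
$4\cos^2(\pi/h)$ with normalization of $K3^{[m]}$ type.
\end{theorem}

\begin{proof}
Since $Z\circ t=\zeta Z$, the image $Z(N)$ is a non-zero ideal in
$\Z[\zeta]$. Cyclotomic fields of degree at most $12$ have class number
one, so this ideal has a generator $\alpha=Z(w_0)$, $w_0\in N$.

The kernel of $Z$ on $N_\Q$ is orthogonal to $P$, hence negative
definite. Its orthogonal complement $N_0\subset N_\Q$ is preserved by
$a$ and $t$, and $Z$ identifies $N_0$ with $\Q(\zeta)$. Let
$s_1=\id,s_2,\dots,s_d$ be the complex embeddings of $\Q(\zeta)$, taken
up to conjugation. The Mukai form is $t$-invariant, so on $N_0$ it
equals $\sum_i\kappa_i|s_iZ(w)|^2$ for some real $\kappa_i$. By
\eqref{positive} and the signature of $N$, we have $\kappa_1>0$, and
$\kappa_i<0$ for $i>1$. Put $p_i(w)=|\kappa_i|\,|s_iZ(w)|^2$. Then
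\begin{equation}\label{square}
 w^2\leq p_1(w)-\sum_{i>1}p_i(w),\qquad w\in N,
\end{equation}
with equality for $w\in N_0$.

Choose $w_1\in N\cap N_0$ such that $z_1=Z(w_1)/\alpha$ is not real and,
if $d>1$,
\begin{equation}\label{cone}
 p_1(w_1)>\sum_{i>1}p_i(w_1),\qquad
 (d-1)\Bigl(\prod_{i>1}p_i(w_1)\Bigr)^{\frac1{d-1}}
 >\frac{\delta^2}4\,p_1(w_1).
\end{equation}
These conditions define an open cone in $N_0\otimes\R$. It is non-empty
since $\delta<2$: take $p_2=\dots=p_d$, with sum slightly smaller than
$p_1$.

Let $r$ be a large positive multiple of the norm of $z_1-\bar z_1$, and
put
\[
 v_0=w_0+rw_1,\qquad v=Bv_0,\qquad z=1+rz_1 .
\]
Then $Z(v_0)=\alpha z$. We have $w_1^2>0$, and
$(Bw_1)^2\geq\delta^2w_1^2$ because $|s_i(1+\zeta^{-1})|\leq\delta$. So
$v_0^2$ and $v^2$ tend to $+\infty$ with $r$. The numbers $z$ and
$\bar z$ are coprime. Indeed, a common prime divisor divides
$r(z_1-\bar z_1)$, hence divides $r$, while $z\equiv1\pmod r$.

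Now let $w\in N$ satisfy $Z(w)=\lambda Z(v)$ with
$0<\lambda\leq\frac12$. Then $Z(w)=\beta Z(v_0)$, where
$\beta=\lambda(1+\zeta^{-1})$. Thus $\beta z\in\Z[\zeta]$. Since
$\bar\beta=\zeta\beta$, we also have $\beta\bar z\in\Z[\zeta]$.
Therefore $\beta$ is a non-zero algebraic integer, and
$|\beta|\leq\delta/2<1$. For $d=1$ this is impossible. For $d>1$ it
gives $\prod_{i>1}|s_i\beta|^2\geq1$. By \eqref{square} and the
inequality of arithmetic and geometric means,
\[
 w^2\leq\frac{\delta^2}4\,p_1(v_0)
 -(d-1)\Bigl(\prod_{i>1}p_i(v_0)\Bigr)^{\frac1{d-1}}.
\]
The right-hand side does not depend on $w$, and by \eqref{cone} it tends
to $-\infty$ with $r$. So \eqref{nowall} holds for large $r$. We
conclude by Corollary~\ref{B.similitude} and
Proposition~\ref{moduli.map}.
\end{proof}

This completes the proof of Theorem~\ref{main.index}.

\section{The diagram $A_4$ and manifolds without isometries}
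\label{sec.golden}

\subsection{The Fibonacci functor}

In this section $h=5$, and $f$ is any polynomial with an isolated
singularity and weights $(1,1,2)$. Let $\phi=\delta=(1+\sqrt5)/2$.
Denote the Galois conjugate of $\xi\in\Q(\phi)$ by $\xi'$.

Since $B_4=0$, the exact sequence of bimodules
$0\to B_{\{3,4\}}(-3)\to B_4\to B_2\to0$ gives $B_2\cong g^3B[1]$. Put
$\tau=g^2B[1]\cong g^{-1}B_2$. From $g^5\cong[-2]$ and \eqref{fusion},
we obtain
\begin{equation}\label{fibonacci}
 \tau^2\cong\id\oplus\,\tau .
\end{equation}
By Corollary~\ref{B.similitude}, $\tau$ preserves each $\PP(\psi)$, and
$Z\circ\tau=\phi Z$.

On $\Lambda$, the functor $\tau$ acts as the self-adjoint operator
$g^{-1}+1+g$. Letting $\phi$ act as $\tau$, we make $\Lambda$ a
$\Z[\phi]$-module of rank $12$. Write $\Lambda_\R=V\oplus V'$, where $V$
and $V'$ are the eigenspaces of $\tau$ for $\phi$ and $\phi'$. The space
$V$ contains $P$ and the period plane of $S$. Hence $V$ has signature
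$(4,8)$, and $V'$ is negative definite.

We will need to vary $f$. By the residue description of cohomology
(\cite{St}), the eigenspace of $a$ which contains $H^{2,0}(S)$ is the
sum of $H^{2,0}(S)$ and a space of type $(1,1)$. The latter is
identified with the degree $5$ part of the Jacobian ring of $f$. This
ring has Hilbert series
\[
 (1+u+u^2+u^3)(1+u^2)(1+u+u^2),
\]
so that part has dimension $4$. Let $T\subset\Lambda_\R$ be the real
subspace on which $a$ has eigenvalues $\zeta^{\pm1}$. It is a Hermitian
space of signature $(1,4)$, and the period plane is a positive complex
line in it. Under the residue description, the differential of the
period map is the projection to the Jacobian ring. So, as $f$ varies in
a small ball, the periods fill an open set $U$ of positive lines in
$T$.

By \eqref{relations}, $g=a$ on $T$, and therefore $V=P\oplus T$. Neither
summand changes when $f$ varies. This is clear for $T$. For $P$ it holds
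because, by \eqref{orlov}, $Z(E)$ is determined by the Euler
characteristics $\chi(\mathcal S,E(j))$. Thus the $\Z[\phi]$-module
structure of $\Lambda$ is constant in the family.

\subsection{Choice of the Mukai vector}

Fix $m\geq1$ and $n\geq3m$. Put $s_0=2m-2$ and $s_1=2n-2$, so that
\begin{equation}\label{gap}
 3s_0-s_1\leq-4 .
\end{equation}
Suppose that $v_0^2=s_0$ and $(\tau v_0)^2=s_1$. Then the projections
of $v_0$ to $V$ and $V'$ have squares $p$ and $-p'$, where
\[
 p=\frac{s_1-\phi^{-2}s_0}{\sqrt5},\qquad
 p'=\frac{s_1-\phi^2s_0}{\sqrt5},\qquad 0<p'\leq p .
\]

\begin{lemma}\label{vector}
For a suitable $f$, there is a class $v_0\in N$ with $v_0^2=s_0$ and
$(\tau v_0)^2=s_1$, such that $L=\Z[\phi]v_0$ is a primitive sublattice
of $\Lambda$.
\end{lemma}

\begin{proof}
We first find such a class in $\Lambda$. Write the Mukai form as
$\tr(\langle\cdot,\cdot\rangle/\sqrt5)$, where
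$\langle\cdot,\cdot\rangle$ is a unimodular symmetric form over
$\Z[\phi]$. The map
\[
 e\longmapsto\bigl(\tr(e/\sqrt5),\ \tr(\phi^2e/\sqrt5)\bigr)
\]
is an isomorphism $\Z[\phi]\to\Z^2$, and it sends $\langle w,w\rangle$
to $(w^2,(\tau w)^2)$. Hence the form $\langle\cdot,\cdot\rangle$ is
even, and we have to represent a given non-zero $e\in2\Z[\phi]$
primitively. At each finite place this is possible, because an even
unimodular lattice of rank $12$ splits off a hyperbolic plane. At the
real places it is possible, because $V$ is indefinite and $p'>0$. The
Hasse principle and strong approximation (\cite[104:3]{OM}) give a
global solution $v_0$.

We now make $v_0$ algebraic. Let $\Gamma$ be the group of
$\Z[\phi]$-linear isometries of $\Lambda$. Since $V'$ is definite,
$\Gamma$ is a lattice in $O(V)=O(4,8)$. By Borel's density theorem, the
projection of the orbit $\Gamma v_0$ to $V$ is unbounded. Its elements
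have the same square, so their directions accumulate at an isotropic
line. A lattice acts minimally on the quadric of isotropic lines
(\cite[Lemma~8.5]{Mo}). Therefore these directions accumulate at every
isotropic line.

The non-zero vectors of $T$ orthogonal to some line of $U$ form an open
cone $\mathcal C=-\mathcal C$ of negative vectors. Since $P$ is
positive, some isotropic vector of $V=P\oplus T$ projects into
$\mathcal C$. Hence so does $\gamma v_0$ for some $\gamma\in\Gamma$.
This means that $\gamma v_0$ is orthogonal to the period of a member of
the family. Replace $v_0$ by $\gamma v_0$.
\end{proof}

\begin{lemma}\label{negative}
If $0\neq\xi\in\Z[\phi]$ and $|\xi|\leq\phi^{-2}|\xi'|$, then
$(\xi v_0)^2\leq-4$. This applies whenever $0<\xi\leq\phi/2$, and
whenever $\xi v_0$ is non-zero and orthogonal to $\tau v_0$.
\end{lemma}

\begin{proof}
We have $\xi'^2\geq\phi^2|\xi\xi'|\geq\phi^2$. By \eqref{gap},
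\[
 (\xi v_0)^2=\xi^2p-\xi'^2p'
 \leq\frac{\xi'^2}{\phi^2}\,(\phi^{-2}p-\phi^2p')
 =\frac{\xi'^2}{\phi^2}\,(3s_0-s_1)\leq-4 .
\]
Let $0<\xi\leq\phi/2$. If $\xi$ is a unit, then $\xi\leq\phi^{-1}$ and
$|\xi/\xi'|=\xi^2\leq\phi^{-2}$. Otherwise $|\xi\xi'|\geq4$, and
$|\xi/\xi'|<1/4<\phi^{-2}$. Finally, $(\xi v_0,\tau v_0)=0$ implies
$|\xi/\xi'|=\phi^{-2}p'/p\leq\phi^{-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main.golden}}

Take $f$ and $v_0$ as in Lemma~\ref{vector}, and put $v=\tau v_0$.

\smallskip\noindent{\em Step 1: the submanifold.}
The space $N_1=N_\R\cap V$ is non-degenerate, and
$\Xi\in N_1\otimes\C$. Deform $\sigma$ to a nearby stability condition
$\sigma_1=(Z_1,\PP_1)$ whose central charge is given by a very general
vector of $N_1\otimes\C$ (\cite{Br1}). Then $Z_1\circ\tau=\phi Z_1$. If
the two slicings are at distance less than $\frac14$, then
$\tau\PP_1(\psi)\subset\PP_1(\psi-\frac12,\psi+\frac12)$. By
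\eqref{fibonacci}, Lemma~\ref{pf} applies to the functors
$\id,\tau,\tau,\id$, with $\epsilon=0$ and the identity as the
autoequivalence. So $\tau$ is a similitude of ratio $\phi$ for
$\sigma_1$.

Let $w\in N$ satisfy $Z_1(w)=\lambda Z_1(v)$ with
$0<\lambda\leq\frac12$. Since $Z_1$ is very general, the projections of
$w$ and $v$ to $V=\Lambda\otimes_{\Z[\phi]}\R$ are proportional. As $L$
is primitive, $w=\xi v_0$ with $\xi\in\Z[\phi]$. Here
$\xi=\lambda\phi$, so $w^2\leq-4$ by Lemma~\ref{negative}. Thus
\eqref{nowall} holds. Proposition~\ref{moduli.map} gives a trianalytic
immersion
\[
 \iota:Y=M(v_0)\longrightarrow M=M(v)
\]
of index $\phi^2$, where $Y$ and $M$ have types $K3^{[m]}$ and
$K3^{[n]}$.

This immersion is injective. Indeed, $\tau E\cong\tau F$ implies
$E\oplus\tau E\cong F\oplus\tau F$ by \eqref{fibonacci}. All four
summands are stable, so $E\cong F$.

\smallskip\noindent{\em Step 2: moving the metric.}
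Identify $H^2(M,\Z)$ with $v^\perp$, and put $V_0=V\cap v^\perp$. This
space has signature $(3,8)$ and contains $W$. By \eqref{pullback},
\begin{equation}\label{conformal}
 q_Y(\iota^*\alpha)=\phi^2q_M(\alpha),\qquad\alpha\in V_0 .
\end{equation}
Let $W_1\subset V_0$ be any $3$-dimensional subspace close to $W$.
Choose in it a class $\omega_1$ orthogonal to $\omega_J,\omega_K$, then
$\omega_2$ orthogonal to $\omega_1,\omega_K$, and then $\omega_3$
orthogonal to $\omega_1,\omega_2$. Normalize these classes to have
square $q(\omega_I)$ and to be close to $\omega_I,\omega_J,\omega_K$.

The K\"ahler condition is open in families. We can therefore apply Yau's
theorem three times, to the first, second and third complex structure
in turn. This gives hyperk\"ahler structures with K\"ahler classes
\[
 (\omega_1,\omega_J,\omega_K),\qquad(\omega_1,\omega_2,\omega_K),\qquad
 (\omega_1,\omega_2,\omega_3).
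\]
By Lemma~\ref{wirtinger} and \eqref{conformal}, the submanifold
$\iota(Y)$ stays trianalytic at each step. We equip $M$ with the last of
these metrics, for a very general $W_1$.

\smallskip\noindent{\em Step 3: isometries.}
Let $\gamma$ be an isometry of $M$. It acts on the algebra of parallel
endomorphisms, which is the quaternion algebra. So $\gamma^*$ acts on
$W_1$ through $SO(3)$. There are only countably many automorphisms of
$H^2(M,\Z)$, and $W_1$ is very general. Hence $\gamma^*$ preserves every
$3$-dimensional subspace of $V_0$. It is therefore a scalar on $V_0$,
and this scalar is $1$. In particular, $\gamma$ is holomorphic.

Being rational, $\gamma^*$ is also the identity on the Galois conjugate
$V'\cap v^\perp$ of $V_0$, and so on all of $L^\perp$. Let $\ell$
generate $L\cap v^\perp$. If $\gamma^*\neq\id$, then
$\gamma^*\ell=-\ell$.

By \cite[Lemma~9.2]{Ma}, $\gamma^*$ acts as $\pm1$ on the discriminant
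group of $v^\perp$. So it extends to an isometry of $\Lambda$ sending
$v$ to $\pm v$. Suppose that $\gamma^*\ell=-\ell$. If the extension
fixes $v$, it is a reflection of the even unimodular lattice $\Lambda$
in the primitive negative vector $\ell$. Then $\ell^2=-2$, contrary to
Lemma~\ref{negative}. Otherwise the extension is $-1$ on $L$ and $1$ on
$L^\perp$. Then $L^*/L$ is killed by $2$, so $|\det L|\leq4$. But by
\eqref{gap},
\[
 \det L=s_0s_1-(s_1-s_0)^2=s_1(3s_0-s_1)-s_0^2\leq-16 .
\]
We conclude that $\gamma^*=\id$. Automorphisms of a manifold of
$K3^{[n]}$ type act faithfully on $H^2$ (\cite{Be}, \cite{HT}), so
$\gamma=\id$. \qed

\section{Appendix. Existence of invariant stability conditions}

We deduce Proposition~\ref{gepner} from the following theorem of
Aravena, Liu and Tevelev. The argument is a variant of Polishchuk's
method of inducing $t$-structures (\cite{Po}); restriction from a Fermat
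hypersurface is also the method of \cite{ALT}.

\begin{theorem}[\cite{ALT}]\label{alt}
Let $A''=\C[u_0,\dots,u_r]/(\sum u_j^h)$, with $\deg u_j=1$. The
category $\D(A'')$ has a stability condition $(Z'',\PP'')$, with $Z''$
defined as in \eqref{charge}, for which the grading shift raises all
phases by $2/h$. It is unique up to even shifts.
\end{theorem}

By uniqueness, $\PP''$ is invariant under permutations of the $u_j$, and
under multiplying them by $h$-th roots of unity.

\subsection{A pair of adjoint functors}

Substitute $y_i=Y_i^{a_i}$ with $\deg Y_i=1$. We get a finite free
extension
\[
 A\subset A'=\C[x,Y_1,Y_2,Y_3]/(x^h+f'),
\]
with an action of $\Delta=\prod_i\mu_{a_i}$. Write the form $f'$ as a
sum $\sum_{j=1}^rl_j^h$ of powers of linear forms. Adding cancelling
terms and averaging over $\Delta$, we may assume that the $l_j$ span all
linear forms in $Y_1,Y_2,Y_3$ and are permuted by $\Delta$. The
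assignment $u_0\mapsto x$, $u_j\mapsto l_j$ defines a surjection
$A''\to A'$. Its kernel is generated by a regular sequence of linear
forms. The action of $\Delta$ lifts to $A''$, and so does
$x\mapsto\zeta x$.

Put $b=\sum_i(a_i-1)$, so that $\Hom_A(A',A)\cong A'(b)$. The functors
\[
 G(E)=A'\otimes_AE,\qquad H(F)=(A'\otimes^L_{A''}F)(b)
\]
preserve perfect complexes. They define $G:\D(A)\to\D(A'')$ and its left
adjoint $H$.

The bimodule $A'\otimes_AA'$ has a filtration whose quotients are the
bimodules $A'(-i)$, $0\leq i\leq b$, twisted by elements of $\Delta$.
Combine this with the Koszul resolution of $A'$ over $A''$. We see that
$GH(F)$ is an iterated extension of objects $\gamma^*F(i-j)[j]$, with
$\gamma\in\Delta$ and $i,j\geq0$. The phases of such an object exceed
those of $F$ by $2i/h+j(1-2/h)\geq0$. Hence
\begin{equation}\label{right.exact}
 GH\,\PP''(\psi,\infty)\subset\PP''(\psi,\infty).
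\end{equation}

Both $A$ and $A''$ have isolated singularities. So the two categories
have finite-dimensional total $\operatorname{Ext}$ and Serre functors,
and each is generated, as a thick subcategory, by the twists of the
residue field (\cite{KST}). The object $H(k)$ is a direct sum of shifted
twists of $k$. Therefore the image of $H$ generates $\D(A)$. In
particular, $GE=0$ implies $E=0$.

\subsection{Proof of Proposition~\ref{gepner}}

Fix $\psi$, and put $\mathcal U=\PP''(\psi,\infty)$ and
$\mathcal V=\PP''(-\infty,\psi]$. For $E\in\D(A)$, consider the
truncation triangle $U_0\to GE\to V$ with $U_0\in\mathcal U$ and
$V\in\mathcal V$. We show that it comes from $\D(A)$.

We construct maps $E=E_0\to E_1\to\cdots$ and compatible triangles
$U_i\to GE_i\to V$ with $U_i\in\mathcal U[i]$. Let $E_{i+1}$ be the cone
of the adjoint map $HU_i\to E_i$. By \eqref{right.exact},
$GHU_i\in\mathcal U[i]$, so $GHU_i\to GE_i$ factors through $U_i$. The
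resulting map $GHU_i\to U_i$ is split by the unit of the adjunction.
Hence its cone $U_{i+1}$ lies in $\mathcal U[i+1]$, and the octahedral
axiom gives the next triangle.

Consider the cohomological functor
$\mathcal F=\varinjlim_i\Hom(\,\cdot\,,E_i)$ on $\D(A)$. For a fixed
$F\in\D(A'')$, Serre duality gives $\Hom(F,\mathcal U[i])=0$ for large
$i$. Therefore
\[
 \mathcal F(HF)=\Hom(F,V).
\]
Since the image of $H$ generates, $\mathcal F$ is of finite type. As
$\D(A)\cong D^b(S)$, it is represented by an object $E_\infty$
(\cite{BV}). By Yoneda's lemma, $G$ sends the natural map
$E\to E_\infty$ to $GE\to V$, as required.

If $GE\in\mathcal U$, then $E_\infty=0$, so the map $E\to E_i$ vanishes
for large $i$. Thus $E$ is a direct summand of an iterated extension of
the objects $HU_j$. By adjunction, $\Hom(E,E')=0$ whenever
$GE'\in\mathcal V$.

These two facts show that the categories
\[
 \PP(\psi)=\{E\in\D(A)\mid GE\in\PP''(\psi)\}
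\]
form a slicing. Since $G$ commutes with $t$ and $a$, this slicing has
the required invariance. Comparing Hilbert series gives
$Z''\circ G=(1-\zeta^{-1})^{r-3}Z$. After translating all phases by a
constant, the slicing is compatible with $Z$.

It remains to check the support property. By \eqref{positive}, the form
$\|w\|^2=C|Z(w)|^2-w^2$ is positive definite on $N_\R$ for large $C$.
So only finitely many $w\in N$ satisfy $w^2\geq-2$ and $|Z(w)|\leq1$.
Every non-zero object of $\PP(\psi)$ has a subobject $F$ with
$\End F=\C$, because passing to the image of a non-zero non-invertible
endomorphism lowers $\dim\End$. For such an $F$, we have $Z(F)\neq0$,
and $v(F)^2\geq-2$ by Serre duality. Hence $|Z|$ is bounded below on
non-zero semistable objects by some $\eta>0$. It follows that each
$\PP(\psi)$ has finite length, and that every stable object $E$
satisfies
\[
 \|v(E)\|^2\leq C|Z(E)|^2+2\leq(C+2\eta^{-2})\,|Z(E)|^2 .
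\]
This proves Proposition~\ref{gepner}. \qed

\begin{thebibliography}{AGHV}
\small

\bibitem[AGV]{AGV} R. Angius, S. Giaccari, R. Volpato,
{\em Topological defects in K3 sigma models}, arXiv:2402.08719.

\bibitem[AGHV]{AGHV} R. Angius, S. Giaccari, S. M. Harrison, R. Volpato,
{\em Non-invertible defects from the Conway SCFT to K3 sigma models II:
duality and Fibonacci defects}, arXiv:2512.19640.

\bibitem[ALT]{ALT} A. Aravena, P. Liu, J. Tevelev,
{\em Gepner stability conditions on hypersurface categories},
arXiv:2611.05350.

\bibitem[BM1]{BM1} A. Bayer, E. Macr\`\i,
{\em Projectivity and birational geometry of Bridgeland moduli spaces},
J. Amer. Math. Soc. 27 (2014).

\bibitem[BM2]{BM2} A. Bayer, E. Macr\`\i,
{\em MMP for moduli of sheaves on K3s via wall-crossing},
Invent. Math. 198 (2014).

\bibitem[Be]{Be} A. Beauville,
{\em Some remarks on K\"ahler manifolds with $c_1=0$},
Progr. Math. 39, Birkh\"auser, 1983.

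\bibitem[BO]{BO} T. Beckmann, G. Oberdieck,
{\em Equivariant categories and fixed loci of holomorphic symplectic
varieties}, arXiv:2006.13899.

\bibitem[BV]{BV} A. Bondal, M. Van den Bergh,
{\em Generators and representability of functors in commutative and
noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Br1]{Br1} T. Bridgeland,
{\em Stability conditions on triangulated categories},
Ann. of Math. 166 (2007).

\bibitem[Br2]{Br2} T. Bridgeland,
{\em Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid,
{\em The McKay correspondence as an equivalence of derived categories},
J. Amer. Math. Soc. 14 (2001).

\bibitem[BR]{BR} I. Brunner, D. Roggenkamp,
{\em B-type defects in Landau--Ginzburg models}, JHEP 08 (2007), 093.

\bibitem[CC]{CC}
{\em Connected components of spaces of stability conditions on twisted
K3 surfaces}, preprint, arXiv:2612.44494.

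\bibitem[CT]{CT} J.-C. Chen, H.-H. Tseng,
{\em A note on derived McKay correspondence}, Math. Res. Lett. 15 (2008).

\bibitem[DRR]{DRR} A. Davydov, A. Ros Camacho, I. Runkel,
{\em $N=2$ minimal conformal field theories and matrix bifactorisations
of $x^d$}, Comm. Math. Phys. 357 (2018).

\bibitem[DHL]{DHL} H. Dell, E. Heng, A. Licata,
{\em Fusion-equivariant stability conditions and Morita duality},
arXiv:2311.06857.

\bibitem[EM]{EM} P. Engel, L. Marquand,
{\em Classification of hyperk\"ahler manifolds}, in: Report on the first
Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[GS]{GS} B. van Geemen, M. Sch\"utt,
{\em On families of K3 surfaces with real multiplication},
arXiv:2310.05196.

\bibitem[GK]{GK} V. Ginzburg, D. Kaledin,
{\em Poisson deformations of symplectic quotient singularities},
Adv. Math. 186 (2004).

\bibitem[GT]{GT} T. Gobet, A.-L. Thiel,
{\em A Soergel-like category for complex reflection groups of rank one},
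arXiv:1812.02284.

\bibitem[HT]{HT} B. Hassett, Yu. Tschinkel,
{\em Hodge theory and Lagrangian planes on generalized Kummer
fourfolds}, Mosc. Math. J. 13 (2013).

\bibitem[J]{J} V. F. R. Jones,
{\em Index for subfactors}, Invent. Math. 72 (1983).

\bibitem[KST]{KST} H. Kajiura, K. Saito, A. Takahashi,
{\em Triangulated categories of matrix factorizations for regular
systems of weights with $\varepsilon=-1$}, Adv. Math. 220 (2009).

\bibitem[KV]{KV} D. Kaledin, M. Verbitsky,
{\em Partial resolutions of Hilbert type, Dynkin diagrams and
generalized Kummer varieties}, arXiv:math/9812078.

\bibitem[KMO]{KMO} L. Kamenova, G. Mongardi, A. Oblomkov,
{\em Fixed loci of symplectic automorphisms of $K3^{[n]}$ and
$n$-Kummer type manifolds}, arXiv:2308.14692.

\bibitem[LO]{LO} V. Lunts, D. Orlov,
{\em Uniqueness of enhancement for triangulated categories},
J. Amer. Math. Soc. 23 (2010).

\bibitem[Ma]{Ma} E. Markman,
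{\em A survey of Torelli and monodromy results for
holomorphic-symplectic varieties}, in: Complex and Differential
Geometry, Springer, 2011.

\bibitem[Mo]{Mo} G. D. Mostow,
{\em Strong rigidity of locally symmetric spaces}, Princeton, 1973.

\bibitem[OM]{OM} O. T. O'Meara,
{\em Introduction to quadratic forms}, Springer, 1963.

\bibitem[Or]{Or} D. Orlov,
{\em Derived categories of coherent sheaves and triangulated categories
of singularities}, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[Po]{Po} A. Polishchuk,
{\em Constant families of $t$-structures on derived categories of
coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky,
{\em $k$-symplectic structures and absolutely trianalytic subvarieties
in hyperk\"ahler manifolds}, arXiv:1409.1100.

\bibitem[St]{St} J. Steenbrink,
{\em Intersection form for quasi-homogeneous singularities},
Compositio Math. 34 (1977).

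\bibitem[Tod]{Toda} Y. Toda,
{\em Gepner type stability conditions on graded matrix factorizations},
arXiv:1302.6293.

\bibitem[To\"e]{Toen} B. To\"en,
{\em The homotopy theory of dg-categories and derived Morita theory},
Invent. Math. 167 (2007).

\bibitem[V1]{V1} M. Verbitsky,
{\em Hyperk\"ahler embeddings II}, arXiv:alg-geom/9403006.

\bibitem[V2]{V2} M. Verbitsky,
{\em Hypercomplex varieties}, arXiv:alg-geom/9703016.

\bibitem[V3]{V3} M. Verbitsky,
{\em Trianalytic subvarieties of the Hilbert scheme of points on a K3
surface}, arXiv:alg-geom/9705004.

\end{thebibliography}

\end{document}
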